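\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\tr}{^{\top}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PN}{\mathcal{P}_N}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\fm}{f_{\min}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{On the attainability of unbiased asymptotic normality in quantile regression with arbitrary fixed effects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Inference in quantile regression with fixed effects currently rests on sufficient conditions, each tied to one estimator and one layout of the effects. We give a condition that is necessary and sufficient, and that applies to every design matrix whose leverages $h_j$ are polynomially small in the sample size $N$. Let the errors be independent, with $s$-H\"older densities ($s\ge1$) that may differ across observations. An estimator with the classical unbiased normal limit for all linear contrasts exists if and only if
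\[
\sum_{j=1}^N\min\big\{v_j^2,\ |v_j|(h_j/\log N)^{(s+1)/2}\big\}\to0
\]
uniformly over unit vectors $v$ in the column space of the design. No balance, sparsity or randomness of the design is assumed. The criterion gives exact thresholds for two-way and three-way panels, and it covers matched data without any spectral gap condition. The positive result extends to serially dependent errors at a logarithmic cost.
\end{abstract}

\section{Introduction}

Quantile regression (QR) is often applied to data that call for many fixed effects. Examples are individual and time effects in panels, pair effects in three-dimensional arrays of trade flows, and worker and firm effects in matched data. Such effects cannot be differenced out of a conditional quantile. They must be estimated, and the estimation error biases the coefficients of interest (Neyman and Scott, 1948). Conventional inference is therefore justified only when the effects are not too numerous.

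Most is known about a balanced panel with $n$ individual effects and $T$ periods. For the estimator of Koenker (2004), Kato, Galvao and Montes-Rojas (2012) prove unbiased asymptotic normality when $n^2(\log n)^3/T\to0$. Galvao, Gu and Volgushev (2020) weaken this to $n(\log T)^2/T\to0$. Galvao and Kato (2016) derive the bias of a smoothed estimator when $n\asymp T$. Arellano, Higgins and Weidner (2026) and Chiang and Wu (2026) derive the bias of the unsmoothed estimator. They justify jackknife corrections up to $n=o(T^3)$ for sufficiently smooth densities and data that are independent over time. Both papers use the fact that profiling out an individual effect leaves a rank statistic, which is special to the one-way layout.

Much less is known for other designs. Chiang, Galvao, Wei and Wu (2026) treat the complete two-way panel with $n\asymp T$, and they leave matched data open. For $p$ general regressors and $N$ observations, the normal approximations of which we are aware require $p=o(\sqrt N)$ or more; see Belloni et al.\ (2019) and He et al.\ (2023). In a one-way panel this is again $n=o(T)$.

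Each of these results concerns a particular estimator, and none says when the incidental parameter problem is beyond repair. This leads to the following question: given a design matrix, is there any estimator that supports the usual normal inference?

The main contribution of this paper is to answer this question for every design with polynomially small leverages. The answer is the criterion displayed in the abstract. When it holds, we construct an estimator that has the classical Bahadur representation for every contrast, including contrasts of the fixed effects, and we provide consistent standard errors. When it fails, no estimator has the classical limit. For the slope in a two-way panel the criterion becomes $\max(n,T)=o(\min(n,T)^s\log^{s+1}N)$. In a three-way array with comparable sides and all pair effects, it holds exactly when $s\ge2$.

Several ingredients of the proofs come from earlier work. Separating the mean of a remainder from its fluctuation is the central idea of Galvao, Gu and Volgushev (2020). Estimating Taylor terms by products of independent estimators is a device from higher-order influence functions (Robins et al., 2008), and we use it in the form given by Koltchinskii and Li (2023). Bonhomme, Jochmans and Weidner (2024) and Bonhomme et al.\ (2026) develop related corrections for smooth models with fixed effects. Gaining a logarithm from a polynomial of growing degree goes back to Lepski, Nemirovski and Spokoiny (1999) and Cai and Low (2011). The lower bound uses the second-moment method for mixtures (Ingster and Suslina, 2003).

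Two difficulties are specific to an arbitrary design. First, higher-order corrections need accurate preliminary fitted values, and no uniformly consistent ones are available to start from. We build them by alternating a corrected Newton step with a convex program that removes the nonlinear error of that step. Second, a lower bound for a given design cannot rely on a decomposition into individuals or on random regressors. We use a prior that depends on the design only through its hat matrix.

Section~\ref{sec:mod} describes the model and the estimator. Section~\ref{sec:theo} contains the results, first for independent and then for dependent data. Section~\ref{sec:conc} concludes. Proofs are given in the Appendix.

\section{The model and estimator}\label{sec:mod}

\subsection{The model}

We observe responses $Y_1,\dots,Y_N$ and a non-random $N\times p$ matrix $X$ of rank $p$ with rows $x_j\tr$. Random regressors are handled by conditioning on them. For a fixed $\tau\in(0,1)$, the distribution function $F_j$ of $Y_j$ satisfies
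\begin{equation}\label{eq:model}
F_j(q_j)=\tau,\qquad q_j:=x_j\tr\theta,\qquad j=1,\dots,N.
\end{equation}
Any of the columns of $X$ may be dummy variables. The densities $f_j$ are unknown and need not be related to each other.

After a change of coordinates we may assume, and do so throughout, that $X\tr X=I_p$. The leverages are then $h_j=\|x_j\|^2$, and we put $h=\max_jh_j$. For $a\in\R^p$ we write $a_j:=x_j\tr a$, so that $\sum_ja_j^2=\|a\|^2$ and $|a_j|\le h_j^{1/2}\|a\|$. For matrices, $\|\cdot\|$ is the operator norm.

We consider contrasts $c\tr\theta$ with $\|c\|=1$. The classical Bahadur representation of such a contrast has leading term $c\tr J^{-1}\sum_jx_j\psi_j$ and variance $\sigma_P^2(c)$, where $P$ is the law of the data and
\[
\psi_j:=\tau-\1\{Y_j\le q_j\},\qquad J:=\sum_jf_j(q_j)x_jx_j\tr,\qquad \sigma_P^2(c):=\tau(1-\tau)\|J^{-1}c\|^2 .
\]
In the original coordinates, $\sigma_P^2(c)$ is the usual sandwich variance.

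\subsection{The estimator}\label{sec:est}

The estimator depends on a set $S\subset\{1,\dots,N\}$ of retained observations, which in the leading examples contains all of them. It also depends on the constants $\epsilon$, $M$, $\fm$ of Section~\ref{sec:ass} and on a large constant $C_b$. Let $m$ be an odd integer in $[10\log N,12\log N]$, and put
\[
\gamma=\frac\epsilon5,\quad \eta=\frac\epsilon{100},\quad R=N^{2\eta},\quad \omega=N^{-\epsilon/3},\quad E_\ell=\max\{N^{1-\ell\gamma},N^\eta\},\quad \bar h_j=\max\{h_j,N^{-1}\}.
\]
Write $[y]_R$ for $y$ truncated to $[-R,R]$, and let $\rho_\tau(y)=y(\tau-\1\{y\le0\})$. Fix a real Schwartz function $K$ whose Fourier transform vanishes outside $[-1,1]$ and equals one near zero. Then $\int K=1$, and all higher moments of $K$ vanish.

Draw independent labels $U_j$, uniform on $[0,1)$. An interval $A$ of length $|A|$ defines a subsample through the weights $w_j^A=|A|^{-1}\1\{j\in S,\,U_j\in A\}$. We define estimators $\wh\theta_\ell(A)$ recursively, starting from $\wh\theta_0(A)=0$. To obtain $\wh\theta_{\ell+1}(A)$, cut one half of $A$ into five equal intervals $A_0,\dots,A_4$, and call the other half $A_5$.

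\medskip\noindent\emph{Step 0 (pilots and correction).} Cut each of $A_0$ and $A_1$ into $m$ equal pieces, and compute $\wh\theta_\ell$ on every piece. Let $\mu_j$ be the median of the $m$ fitted values for observation $j$ obtained from $A_0$. Let $\vartheta^1,\dots,\vartheta^m$ be the estimates obtained from $A_1$, and let $\vartheta=\wh\theta_\ell(A_2)$. Define
\[
b_j=C_b\Big(\frac{\bar h_j}{m|A|}\Big)^{1/2},\qquad
\wh F_j(y)=\int_{-\infty}^{(y-Y_j)/b_j}K(u)\,du,\qquad
\Pi_{jk}=\Big[\frac1{k!}\prod_{l=1}^k\frac{\vartheta^l_j-\mu_j}{b_j}\Big]_R .
\]
The correction to the $j$th score at a point $y$ is
\begin{equation}\label{eq:corr}
\wh\Delta_j(y)=\wh F_j(\mu_j)+\wh F_j'(\mu_j)\,y^\circ-\wh F_j(\mu_j+y^\circ)+\sum_{k=2}^mb_j^k\,\wh F_j^{(k)}(\mu_j)\,\Pi_{jk},\qquad y^\circ=[y-\mu_j]_{Rb_j}.
\end{equation}

\noindent\emph{Step 1 (Jacobian).} Put
\[
\wh J_0=\frac1{2\omega}\sum_jw_j^{A_3}\1\{|Y_j-\mu_j|\le\omega\}x_jx_j\tr .
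\]
Let $B$ be the positive part of the symmetric matrix $\frac12\fm I-\wh J_0$, and set $\wh J=\wh J_0+B$.

\medskip\noindent\emph{Step 2 (corrected Newton step).} Put
\[
\vartheta^+=\vartheta-\wh J^{-1}\sum_jw_j^{A_5}x_j\big(\1\{Y_j\le\vartheta_j\}-\tau+\wh\Delta_j(\vartheta_j)\big).
\]

\noindent\emph{Step 3 (cleaning).} Set $\wh\theta_{\ell+1}(A)=\vartheta^++\wh u$, where $\wh u$ minimizes the convex function
\[
u\mapsto\sum_jw_j^{A_4}\Big\{\rho_\tau(Y_j-\vartheta_j^+-u_j)+\tfrac12\big(|\vartheta^+_j+u_j|-M-1\big)_+^2+\wh\Delta_j(\vartheta_j^+)\,u_j\Big\}
\]
over the symmetric convex set
\[
\U=\big\{\wh J^{-1}(Bz+X\tr y):\ z\in\R^p,\ y\in\R^N,\ \|z\|\le E_\ell,\ \|y\|_1\le N^\eta E_\ell^2\big\}.
\]

Finally, let $\ell^*=\lceil1/\gamma\rceil$. Run Steps 0--2 with $\ell=\ell^*$ and $A=[0,1)$ twice, letting each half of $[0,1)$ serve once as $A_5$. The estimator $\wh\theta$ is the average of the two values of $\vartheta^+$. Its standard error is $\wh\sigma(c)=\{\tau(1-\tau)\}^{1/2}\|\wh J^{-1}c\|$, with $\wh J$ taken from either run.

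\section{Asymptotic theory}\label{sec:theo}

\subsection{Basic assumptions}\label{sec:ass}

Fix $s\ge1$, $\epsilon\in(0,1]$ and $L,\fm>0$. With $\bar s=\lceil s\rceil-1$, let $\|f\|_{(s)}$ be the sum of $\max_{k\le\bar s}\|f^{(k)}\|_\infty$ and the H\"older constant of order $s-\bar s$ of $f^{(\bar s)}$. We consider a sequence of designs with $N\to\infty$ and make the following assumptions.
\begin{itemize}
\item[(A0)] $h\le N^{-\epsilon}$.
\item[(A1)] Model \eqref{eq:model} holds with $\max_j|q_j|\le M$, where $1\le M\le(\log N)^{1/\epsilon}$.
\item[(A2)] $\|f_j\|_{(s)}\le L$ for all $j$.
\item[(A3)] $f_j(q_j)\ge\fm$ for all $j$.
\end{itemize}
Condition (A0) is the only restriction on the design. In a panel it says that each effect is estimated from polynomially many observations. Condition (A1) bounds the conditional quantiles by a constant that may grow slowly. Condition (A2) makes each $f_j$ bounded by $L$ and $L$-Lipschitz, and $s=1$ corresponds to the smoothness assumed by Galvao, Gu and Volgushev (2020). No moments and no stationarity are required.

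Statements of necessity require the model not to be too small. For them we assume that $\fm$ is below, and $L$ is above, a constant that depends only on $\tau$ and $s$.

\subsection{The independent case}

Let $\PN$ be the set of all laws that satisfy (A1)--(A3) and
\begin{itemize}
\item[(I)] $Y_1,\dots,Y_N$ are independent.
\end{itemize}
For a unit vector $c$, let $v_j=x_j\tr c$ be the least squares weights of the contrast. Define
\[
\lambda_j=\Big(\frac{h_j}{\log N}\Big)^{(s+1)/2},\qquad \Lambda_N(c)=\sum_j\min\{v_j^2,\lambda_j|v_j|\},\qquad \Lambda_N=\sup_{\|c\|=1}\Lambda_N(c).
\]
These quantities depend only on $s$ and the design. The main result is the following.

\begin{theorem}\label{th:main}
Assume (A0). There exists a sequence of estimators $\wh\theta$ such that
\begin{equation}\label{eq:normal}
\sup_{P\in\PN}\ \sup_{\|c\|=1}\ \sup_{y\in\R}\Big|P\Big(\frac{c\tr(\wh\theta-\theta)}{\sigma_P(c)}\le y\Big)-\Phi(y)\Big|\to0
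\end{equation}
if and only if $\Lambda_N\to0$. In that case the estimator of Section~\ref{sec:est}, with $S$ as in Lemma~\ref{lem:S}, satisfies \eqref{eq:normal}. It also does so with $\wh\sigma(c)$ in place of $\sigma_P(c)$.
\end{theorem}

Sufficiency follows from a Bahadur representation. For a set $S$ put $J_S=\sum_{j\in S}f_j(q_j)x_jx_j\tr$ and
\[
\sB_S=\sup_{\|a\|=1}\sum_{j\in S}\lambda_j|a_j|,\qquad \sD_S=\sup_{\|a\|=1}\sum_{j\notin S}a_j^2 .
\]
Here $\sB_S$ measures the bias caused by the retained observations, and $\sD_S$ measures the information in the discarded ones.

\begin{theorem}\label{th:bahadur}
Assume (A0), $\sD_S\le1/10$ and $\sB_S\le\log N$. Let $C_b$ be large enough in terms of $\epsilon$, $L$ and $\fm$. There is a constant $C$ such that, for all large $N$, every $P\in\PN$ and every unit vector $c$, with probability at least $1-N^{-\epsilon/200}$,
\[
\Big|c\tr(\wh\theta-\theta)-c\tr J_S^{-1}\sum_{j\in S}x_j\psi_j\Big|\le C\big(\sB_S+N^{-\epsilon/6}\big)
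\qquad\text{and}\qquad \|\wh J-J_S\|\le N^{-\epsilon/6}.
\]
\end{theorem}

\begin{lemma}\label{lem:S}
For every design there is a set $S$, depending only on $X$ and $s$, with $\max\{\sB_S,\sD_S\}\le16\Lambda_N$.
\end{lemma}

Since $\sB_S^2\le\sum_j\lambda_j^2$, no observation needs to be discarded when
\begin{equation}\label{eq:simple}
\sum_jh_j^{s+1}=o(\log^{s+1}N).
\end{equation}
The estimator then does not depend on $s$. Necessity holds contrast by contrast.

\begin{theorem}\label{th:lower}
Assume (A0). Let $c=c_N$ be unit vectors, and let $\wh\Theta$ be any, possibly randomized, estimator of $c\tr\theta$.
\begin{itemize}
\item[(i)] If $(\wh\Theta-c\tr\theta)/\sigma_P(c)$ converges in distribution to $\mathcal N(0,1)$ uniformly over $\PN$, then $\Lambda_N(c)\to0$.
\item[(ii)] If $\min_{j:v_j\ne0}\lambda_j/|v_j|\to\infty$, then for every $y>0$,
\[
\liminf_{N\to\infty}\sup_{P\in\PN}P\big(|\wh\Theta-c\tr\theta|>y\,\sigma_P(c)\big)\ge\tfrac12 .
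\]
\end{itemize}
\end{theorem}

\begin{remark}[Intuition for the upper bound]
We write each estimate as $\theta+\xi+e$. The part $\xi$ is centered noise of the usual size in every direction. The part $e$ is arbitrary, with $\|e\|\le E$. The correction \eqref{eq:corr} removes the bias that $\xi$ causes in the $j$th score, up to order $\lambda_j$.

The part $e$ is harder to handle, because many of the fitted errors $e_j$ can be of order one. A Newton step then need not reduce $\|e\|$. However, its nonlinear error is essentially $\wh J^{-1}X\tr y$ with $|y_j|\lesssim e_j^2$, so it lies in a known image of an $\ell_1$-ball of radius about $E^2$. A noise vector has inner product at most about $h^{1/2}E^2$ with any element of this set, whatever $p$ and $X$ are. Step 3 therefore recovers the nonlinear error to within about $h^{1/4}E$, and a bounded number of rounds makes $e$ negligible.
\end{remark}

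\begin{remark}[Intuition for the lower bound]
Give $\theta$ a standard Gaussian prior on $c^\perp$. Even after the data are seen, $q_j$ remains uncertain on the scale $h_j^{1/2}$. Now add to $F_j$ a ripple of wavelength $(h_j/\log N)^{1/2}$, centered at the quantile. Smoothness allows an amplitude of order $\lambda_j$, and the ripple moves the quantile by about that amount. Its phase is unknown, so it averages out. Hence, of a shift $v_j$ in the $j$th quantile, a part of order $\min\{|v_j|,\lambda_j\}$ is invisible. This removes a fraction of order $\Lambda_N(c)$ of the information about $c\tr\theta$.
\end{remark}

\subsection{Panels, arrays and networks}

Suppose that, in the original coordinates, $X$ consists of dummy variables and a fixed number of regressors with slope $\beta$. Let $\wt z_j$ be the residuals from projecting these regressors on the dummies.
\begin{itemize}
\item[(P)] The $\wt z_j$ are uniformly bounded, and the eigenvalues of $N^{-1}\sum_j\wt z_j\wt z_j\tr$ are bounded away from zero. The leverages of the dummy matrix are all of exact order $h_*$, where $h_*\ge1/N$.
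\end{itemize}

\begin{corollary}\label{cor}
Assume (A0) and (P), and put $\nu_N=N(h_*/\log N)^{s+1}$. Uniformly over $\PN$, a given component of $\beta$ can be estimated
\begin{itemize}
\item[(i)] with the classical unbiased normal limit if and only if $\nu_N\to0$;
\item[(ii)] at rate $\sqrt N$ if and only if $\nu_N=O(1)$.
\end{itemize}
\end{corollary}

For complete layouts, condition (i) takes the following form.
\begin{center}
\begin{tabular}{lll}
\toprule
Effects & $h_*$ & Necessary and sufficient condition\\
\midrule
$\alpha_i$ & $1/T$ & $n=o(T^s\log^{s+1}N)$\\
$\alpha_i+\alpha_t'$ & $1/\min(n,T)$ & $\max(n,T)=o(\min(n,T)^s\log^{s+1}N)$\\
$\alpha_{ik}+\alpha'_{it}+\alpha''_{kt}$ & $1/\min_ln_l$ & $n_1n_2n_3=o(\min_ln_l^{s+1}\log^{s+1}N)$\\
\bottomrule
\end{tabular}
\end{center}
In the last row the array has size $n_1\times n_2\times n_3$. If the three sides are of the same order, both (i) and (ii) hold for $s\ge2$, and both fail for $s<2$.

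Incomplete layouts need no separate theory. In an unbalanced one-way panel with bounded $N\wt z_j\tr(\sum_k\wt z_k\wt z_k\tr)^{-1}\wt z_j$, condition \eqref{eq:simple} reads $\sum_iT_i^{-s}=o(\log^{s+1}N)$. In matched data each observation is an edge between a worker and a firm, and its leverage in the dummy matrix is the effective resistance across that edge. Thus, under (A0) and the same bound on the regressors, it suffices that the $(s+1)$th powers of these resistances sum to $o(\log^{s+1}N)$. This requires no lower bound on the spectral gap of the graph, the measure of connectivity used by Jochmans and Weidner (2019) for linear models.

\subsection{The dependent case}

We now index observations by $j=(i,t)$ and replace (I) by the following condition. The design remains arbitrary and non-random, so the regressors are strictly exogenous.
\begin{itemize}
\item[(D)] The sequences $(Y_{it})_t$ are independent across $i$. Their $\beta$-mixing coefficients at lag $k$ are at most $C_\beta b_\beta^k$, with fixed $C_\beta>0$ and $b_\beta\in(0,1)$.
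\end{itemize}

\begin{theorem}\label{th:dep}
Assume (A0)--(A3), (D) and $\sum_jh_j^{s+1}\to0$. There is an estimator $\wt\theta$ such that, uniformly over these laws and over unit vectors $c$,
\[
c\tr(\wt\theta-\theta)=c\tr J^{-1}\sum_jx_j\psi_j+o_P(1).
\]
If the variance $V_N$ of the leading term is bounded away from zero, then $V_N^{-1/2}c\tr(\wt\theta-\theta)$ converges in distribution to $\mathcal N(0,1)$.
\end{theorem}

Independent data are a special case of (D). Hence, for the designs of Corollary~\ref{cor}, the growth condition in Theorem~\ref{th:dep} is sharp up to the factor $\log^{s+1}N$.

\section{Conclusion}\label{sec:conc}

Whether QR with fixed effects admits classical inference is decided by a single functional of the design and of the smoothness of the densities. The layout of the effects matters only through that functional.

The estimator is built to establish attainability. It uses $(\log N)^{O(1/\epsilon)}$ subsamples and depends on the constants in the assumptions, and we make no claim about its performance in samples of realistic size. The results also do not cover leverages of order one, which occur in matched data with short work histories. Simpler estimators that reach the same threshold, predetermined regressors, and the exact threshold under dependence are left open.

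\appendix
\section{Appendix}

\subsection{Conventions and standard inequalities}

Throughout, $N$ is large. Constants $C$ depend only on the constants in the assumptions and in the construction. We write $a\lessapprox b$ if $a\le C(\log N)^Cb$. An event holds \emph{with high probability} (whp) if its complement has probability $\lessapprox N^{-\eta}$. This property is preserved under intersection of $(\log N)^C$ events.

We use the following standard facts; see Boucheron, Lugosi and Massart (2013), Ledoux and Talagrand (1991) and Tropp (2012).
\begin{itemize}
\item[(T1)] (Rosenthal) If the $Z_j$ are independent and centered with $|Z_j|\le a$, then for $r\ge2$ we have $\|\sum Z_j\|_{L_r}\le C_r\{(\sum\E Z_j^2)^{1/2}+a\}$.
\item[(T2)] (Matrix Bernstein) If the $Z_j$ are independent, centered, symmetric $p\times p$ matrices with $\|Z_j\|\le a$ and $\|\sum\E Z_j^2\|\le V$, then $P(\|\sum Z_j\|>y)\le2p\exp\{-y^2/(2V+2ay/3)\}$.
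\item[(T3)] (Symmetrization and contraction) Let $\phi_j$ be independent random $1$-Lipschitz functions with $\phi_j(0)=0$, and let $\varepsilon_j$ be independent random signs. Then $\E\sup_{y\in\mathcal Y}|\sum_j\{\phi_j(y_j)-\E\phi_j(y_j)\}|\le4\E\sup_{y\in\mathcal Y}|\sum_j\varepsilon_jy_j|$.
\item[(T4)] (Gaussian concentration) If $G$ is an $l$-Lipschitz function of a standard Gaussian vector, then $\E e^{G}\le e^{\E G+l^2/2}$.
\item[(T5)] (Bernstein) Since the Fourier transform of $K$ is supported in $[-1,1]$, we have $\|K^{(k)}\|_{L_u}\le\|K\|_{L_u}$ for all $k$ and $u\in\{1,2,\infty\}$.
\end{itemize}

Let $r=\lceil3/\eta\rceil$. A random vector $Z\in\R^p$ is \emph{centered with scale $\sigma$ given $\F$} if $\E[Z|\F]=0$ and $\E[|a\tr Z|^r|\F]\le(\sigma\|a\|)^r$ for all $a$. If $\sigma\lessapprox1$, then Markov's inequality and the union bound give, whp,
\begin{equation}\label{eq:sup}
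|Z_j|\le N^\eta\bar h_j^{1/2}\quad\text{for all }j .
\end{equation}

\subsection{Proof of Theorem~\ref{th:bahadur}}

The construction uses $\lessapprox1$ intervals, and each satisfies $|A|^{-1}\lessapprox1$. Let $W^A=\mathrm{diag}(w_j^A)$ and $J^A=\sum_jw_j^Af_j(q_j)x_jx_j\tr$. By (T2), whp all these intervals satisfy
\begin{equation}\label{eq:labels}
\Big\|X\tr W^AX-\sum_{j\in S}x_jx_j\tr\Big\|\le N^{-\epsilon/3},\qquad \|J^A-J_S\|\le N^{-\epsilon/3}.
\end{equation}
We condition on labels for which \eqref{eq:labels} holds. Then
\[
\tfrac12I\preceq X\tr W^AX\preceq2I,\qquad \|X\tr W^Ay\|\lessapprox\|y\|\quad\text{for } y\in\R^N,
\]
and subsamples from disjoint intervals are independent. Note also that $J_S\succeq0.9\fm I$ and $\|\wh J^{-1}\|\le2/\fm$.

We prove the following statement by induction on $\ell\le\ell^*$. Here $\sigma_\ell=C_*^\ell$, and $C_*\ge1$ depends only on $\epsilon$, $L$ and $\fm$.
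\begin{itemize}
\item[$(H_\ell)$] $\wh\theta_\ell(A)=\theta+\xi+e$, where $\xi$ and $e$ are functions of the subsample $A$, the vector $\xi$ is centered with scale $\sigma_\ell|A|^{-1/2}$, and $\|e\|\le E_\ell$ whp.
\end{itemize}
For $\ell=0$ take $\xi=0$ and $e=-\theta$, and note that $\|\theta\|\le M\sqrt N\le E_0$.

Now assume $(H_\ell)$, fix $A$, and write $E=E_\ell$. Let $\F$ be generated by the subsamples $A_0$ and $A_3$. The quantities $\mu_j$, $\wh J$, $B$ and $\U$ are $\F$-measurable. The noise of each of the $2m$ pilots from $A_0$ and $A_1$ has scale $\varsigma:=\sigma_{\ell^*}(10m/|A|)^{1/2}$, and $1\le\varsigma\lessapprox1$. We have
\[
\varsigma\bar h_j^{1/2}=\kappa m\,b_j,\qquad \kappa:=\sqrt{10}\,\sigma_{\ell^*}/C_b .
\]
Since $C_*$ does not depend on $C_b$, we may choose $C_b$ so that $\kappa\le\eta/100$. Then $e^{6\kappa m}\le N^\eta$.

Let $\bar e_j$ be the largest value of $|e_j|$ among these $2m$ pilots, and put $d_j=q_j-\mu_j$. By Chebyshev's inequality and independence, the probability that at least half of the pilots from $A_0$ have $|\xi_j|>4\varsigma\bar h_j^{1/2}$ is at most $2^m16^{-m/2}\le N^{-6}$. Hence, whp,
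\begin{equation}\label{eq:median}
\sum_j\bar e_j^2\le2mE^2,\qquad |d_j|\le4\varsigma\bar h_j^{1/2}+\bar e_j\quad\text{for all }j .
\end{equation}
Finally, put $\mathsf b=|A|^{-(s+3)/2}(\sB_S+N^{-1/2})$, so that $\mathsf b\lessapprox1$.

\subsubsection*{The corrected score}

\begin{lemma}\label{lem:score}
Let $A'\in\{A_4,A_5\}$ and $w_j=w_j^{A'}$. Let $\xi$ and $e$ be functions of the observations outside $A'$. Suppose that $\xi$ is centered with scale $\lessapprox1$ given $\F$, and that $\|e\|\le N^\eta E$ whp. Then
\[
\sum_jw_jx_j\big\{F_j(q_j+\xi_j)-\tau+\wh\Delta_j(q_j+\xi_j+e_j)\big\}=J^{A'}\xi+\zeta+\varrho,
\]
where $\zeta$ is centered with scale $N^{-\gamma}$ given $\F$, and whp $\|\varrho\|\le C\mathsf b+N^{-\epsilon/3}E$.
\end{lemma}

\begin{proof}
Let $\wt F_j(y)=\E\wh F_j(y)=\int K(u)F_j(y-b_ju)\,du$. The vanishing moments of $K$, together with (A2) and (T5), give
\begin{equation}\label{eq:kernel}
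|\wt F_j-F_j|\le Cb_j^{s+1},\qquad |\wt F_j'-f_j|\le Cb_j,\qquad |\wt F_j^{(k)}|\le Cb_j^{2-k}\quad(k\ge2).
\end{equation}
For $k\ge1$ they also give $|b_j^k\wh F_j^{(k)}|\le C$ and $\E(b_j^k\wh F_j^{(k)}(y))^2\le Cb_j$. All these constants are independent of $k$.

\emph{Sampling noise.} Let $\bar\Delta_j$ be \eqref{eq:corr} at the point $q_j+\xi_j+e_j$, with $\wt F_j$ in place of $\wh F_j$. This is the mean of $\wh\Delta_j$ given the observations outside $A'$. The first three terms of \eqref{eq:corr} equal $\int_0^{y^\circ}\{\wh F_j'(\mu_j)-\wh F_j'(\mu_j+u)\}\,du$. Therefore
\[
|\wh\Delta_j|\le CRm,\qquad |\bar\Delta_j|\le CR^2mb_j^2,
\]
and the conditional variance of $\wh\Delta_j$ is at most $CR^2m^2b_j$. By (T1), the vector $\zeta_1=\sum_jw_jx_j(\wh\Delta_j-\bar\Delta_j)$ is centered with scale $\lessapprox RN^{-\epsilon/4}$ given $\F$.

\emph{Observations with a poor pilot.} Let $\G=\{j:|d_j|\le5\varsigma\bar h_j^{1/2}\}$, which is $\F$-measurable. By \eqref{eq:median}, whp $\sum_{j\notin\G}\bar h_j\le\sum_j\bar e_j^2\lessapprox E^2$. By \eqref{eq:sup},
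\[
|F_j(q_j+\xi_j)-\tau-f_j(q_j)\xi_j+\bar\Delta_j|\lessapprox R^2\bar h_j .
\]
So the indices $j\notin\G$ contribute $\lessapprox R^2N^{-\epsilon/2}E$ to $\varrho$.

\emph{Removing the truncations and the errors $e$.} Write $\xi^l$ for the noise of $\vartheta^l$. For $j\in\G$ define
\[
\Delta_j^*=\wt F_j(\mu_j)+\wt F_j'(\mu_j)(d_j+\xi_j)-\wt F_j(q_j+\xi_j)+\sum_{k=2}^m\frac{\wt F_j^{(k)}(\mu_j)}{k!}\prod_{l\le k}(d_j+\xi_j^l).
\]
The $\xi^l$ are independent of each other and of $\F$. So, given $\F$,
\[
\Big\|\frac1{k!\,b_j^k}\prod_{l\le k}(|d_j|+|\xi_j^l|+b_j)\Big\|_{L_r}\le\frac{(1+6\kappa m)^k}{k!}\le e^{1+6\kappa m}\le 3N^\eta .
\]
Hence whp all these normalized products are at most $R$. By \eqref{eq:sup}, whp also $|d_j+\xi_j|\le Rb_j$ for all $j\in\G$. On these events,
\[
\Big|\Pi_{jk}-\frac1{k!\,b_j^k}\prod_{l\le k}(d_j+\xi_j^l)\Big|\le\frac{2Rm\,\bar e_j}{b_j}.
\]
For $\bar e_j\le b_j$ this follows by changing one factor at a time. For $\bar e_j>b_j$ it holds because both terms are bounded by $R$. Moreover, the map $u\mapsto\wt F_j'(\mu_j)u-\wt F_j(\mu_j+u)$ is $CRb_j$-Lipschitz on $[-Rb_j,Rb_j]$. Thus $|\bar\Delta_j-\Delta_j^*|\lessapprox Rb_j(\bar e_j+|e_j|)$. These differences contribute $\lessapprox RN^{\eta-\epsilon/2}E$ to $\varrho$.

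\emph{The main term.} For $j\in\G$ we have the identity
\begin{align*}
F_j(q_j+\xi_j)-\tau+\Delta_j^*-f_j(q_j)\xi_j
={}&\Big\{\sum_{k=0}^m\frac{\wt F_j^{(k)}(\mu_j)}{k!}d_j^k-\tau\Big\}+(F_j-\wt F_j)(q_j+\xi_j)\\
&+\{\wt F_j'(\mu_j)-f_j(q_j)\}\xi_j\\
&+\sum_{k=2}^m\frac{\wt F_j^{(k)}(\mu_j)}{k!}\Big\{\prod_{l\le k}(d_j+\xi_j^l)-d_j^k\Big\}.
\end{align*}
The Taylor polynomial in the first line differs from $\wt F_j(q_j)$ by at most $Cb_j^2(5\kappa m)^{m+1}/(m+1)!\le Cb_j^2N^{-10}$. So the first line is $O(b_j^{s+1}+N^{-10})$ by \eqref{eq:kernel}. Its contribution to $\varrho$ is at most
\[
C\sup_{\|a\|=1}\sum_jw_j|a_j|(b_j^{s+1}+N^{-10})\le C\mathsf b .
\]

Let $\zeta_2$ and $\zeta_3$ be the sums over $j\in\G$ of $w_jx_j$ times the second and the third line, respectively. The coefficients in the second line are $\F$-measurable and $\lessapprox N^{-\epsilon/2}$. So $\zeta_2$ is centered with scale $\lessapprox N^{-\epsilon/2}$ given $\F$.

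For $\zeta_3$, telescope the product. Then $a\tr\zeta_3$ is a sum over $l\le k\le m$ of terms $(\sum_{j\in\G}t_jx_j)\tr\xi^l$, where
\[
t_j=w_ja_j\frac{\wt F_j^{(k)}(\mu_j)}{k!}\,d_j^{k-l}\prod_{l'<l}(d_j+\xi_j^{l'}).
\]
The $t_j$ are independent of $\xi^l$. Given $\F$, they satisfy
\[
\|t_j\|_{L_r}\le Cw_j|a_j|\,b_j\,\frac{(6\kappa m)^{k-1}}{k!}\le Cw_j|a_j|\,b_jN^\eta .
\]
By Minkowski's inequality, each term is centered with $L_r$-norm at most $\varsigma(\sum_j\|t_j\|_{L_r}^2)^{1/2}\lessapprox N^{\eta-\epsilon/2}\|a\|$.

Put $\zeta=\zeta_1+\zeta_2+\zeta_3$. Its scale is $\lessapprox N^{-0.23\epsilon}$, which is below $N^{-\gamma}$. Collecting the contributions to $\varrho$ completes the proof.
\end{proof}

\subsubsection*{The Newton step}

\begin{lemma}\label{lem:newton}
We have $\vartheta^+=\theta+\xi^++e^++u^+$, where the three error terms are functions of the subsample $A\setminus A_4$. The vector $\xi^+$ is centered with scale $C_*\sigma_\ell|A|^{-1/2}$ given $\F$. With high probability,
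\[
u^+\in\U,\qquad\|u^+\|\lessapprox E,\qquad\|e^+\|\le C\mathsf b+N^{-\epsilon/4}E,\qquad\|B\|_F\lessapprox N^{-\epsilon/2}E,
\]
where $\|\cdot\|_F$ is the Frobenius norm.
\end{lemma}

\begin{proof}
Let $\wt f_j=\{F_j(\mu_j+\omega)-F_j(\mu_j-\omega)\}/(2\omega)$. Let $D$ be the diagonal matrix with entries $D_j=\{\wt f_j-f_j(q_j)\}\1\{|d_j|>\omega\}$. If $|d_j|\le\omega$, then $|\wt f_j-f_j(q_j)|\le2L\omega$. By \eqref{eq:median}, whp $|D_j|\le L\min\{1,4\bar e_j\}$ for all $j$.

Given $\mu$, apply (T2) to $\wh J_0$, with $a$ and $V$ both $\lessapprox h/\omega$. Together with \eqref{eq:labels}, this shows that whp
\begin{equation}\label{eq:jac}
\|\wh J_0-J_S-X\tr W^{A_3}DX\|\lessapprox N^{-\epsilon/3}.
\end{equation}
The entries with $|D_j|\le\fm/8$ contribute at most $\fm/4$ to $\|X\tr W^{A_3}DX\|$. Hence
\[
\tfrac12\fm I-\wh J_0\preceq Q:=L\sum_{j:|D_j|>\fm/8}w_j^{A_3}x_jx_j\tr .
\]
By \eqref{eq:median}, this sum has $\lessapprox E^2$ terms. Monotonicity of eigenvalues gives $\mathrm{tr}\,B\le\mathrm{tr}\,Q\lessapprox hE^2$. Also $\|B\|\le\fm/2$, because $\wh J_0\succeq0$. The bound on $\|B\|_F$ follows.

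Write $\vartheta=\theta+\xi+e$ as in $(H_\ell)$, and put
\[
Z=\sum_jw_j^{A_5}x_j\big(\1\{Y_j\le\vartheta_j\}-F_j(\vartheta_j)\big),\qquad o_j=F_j(\vartheta_j)-F_j(q_j+\xi_j)-f_j(q_j+\xi_j)e_j .
\]
Then $|o_j|\le L\min\{e_j^2,|e_j|\}$. Apply Lemma~\ref{lem:score} with $A'=A_5$. This gives the claimed decomposition with
\begin{align}
\xi^+&=(I-\wh J^{-1}J^{A_5})\xi-\wh J^{-1}(Z+\zeta),\label{eq:xi}\\
u^+&=\wh J^{-1}(Be+X\tr y),\qquad y_j=w_j^{A_3}D_je_j-w_j^{A_5}o_j,\label{eq:u}\\
e^+&=\wh J^{-1}\Big[(\wh J_0-J^{A_5}-X\tr W^{A_3}DX)e-\sum_jw_j^{A_5}x_j\{f_j(q_j+\xi_j)-f_j(q_j)\}e_j-\varrho\Big].\nonumber
\end{align}
By (T1), $Z$ is centered with scale $C_r|A|^{-1/2}$ given the observations outside $A_5$, for a constant $C_r$ that depends only on $r$. Since $\|\wh J^{-1}\|\le2/\fm$ and $\|J^{A_5}\|\le2L$, the claim about $\xi^+$ holds with a constant $C_*$ that does not involve $C_b$.

The bound on $e^+$ follows from \eqref{eq:sup}, \eqref{eq:labels}, \eqref{eq:jac} and Lemma~\ref{lem:score}. Finally, $|y_j|\lessapprox|e_j|\min\{1,|e_j|+\bar e_j\}$. Hence $\|y\|\lessapprox E$ and $\|y\|_1\lessapprox E^2$, which gives the claims about $u^+$.
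\end{proof}

\subsubsection*{The cleaning step}

\begin{lemma}\label{lem:clean}
For $\ell<\ell^*$, $(H_\ell)$ implies $(H_{\ell+1})$.
\end{lemma}

\begin{proof}
Put $g=\wh u+u^+$ and $z=\theta+\xi^++e^+$. Then $\wh\theta_{\ell+1}(A)=\theta+\xi^++(e^++g)$, and it remains to bound $\|g\|$. Write $w_j=w_j^{A_4}$.

\emph{The size of $\U$.} Let $Z$ be centered with scale $\lessapprox1$ given $\F$. Then
\begin{align*}
\E\Big[\sup_{u\in\U}|u\tr Z|\,\Big|\,\F\Big]&\le E\,\E\big[\|B\wh J^{-1}Z\|\,\big|\,\F\big]+N^\eta E^2\,\E\Big[\max_j|x_j\tr\wh J^{-1}Z|\,\Big|\,\F\Big]\\
&\lessapprox E\|B\|_F+N^{\eta+1/r}h^{1/2}E^2 .
\end{align*}
By Lemma~\ref{lem:newton}, whp the right side is $\lessapprox N^{2\eta-\epsilon/2}E^2$. Markov's inequality then gives, whp,
\begin{equation}\label{eq:width}
\sup_{u\in2\U}|u\tr Z|\lessapprox N^{3\eta-\epsilon/2}E^2 .
\end{equation}
Next, let $\mathbb G$ be the supremum over $u\in2\U$ of the absolute difference between
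\[
\sum_jw_j\{\rho_\tau(Y_j-z_j-u_j)-\rho_\tau(Y_j-z_j)\}
\]
and its mean given the observations outside $A_4$. By (T3) and the preceding calculation with $Z=\sum_jw_j\varepsilon_jx_j$, the bound \eqref{eq:width} also holds for $\mathbb G$.

\emph{Curvature.} Define
\[
G_j(y)=F_j(y)-\tau+\mathrm{sign}(y)(|y|-M-1)_+ .
\]
This function is nondecreasing and $(L+1)$-Lipschitz. Its slope is at least $\fm/2$ within distance $\fm/(2L)$ of $q_j$, and at least one outside $[-M-1,M+1]$. By \eqref{eq:sup}, whp $|\xi_j^+|\le\fm/(4L)$ for all $j$. Then $|G_j(q_j+\xi_j^++y)-G_j(q_j+\xi_j^+)|\ge|y|/(CM)$ for all $y$. Therefore
\begin{equation}\label{eq:curv}
\int_0^{g_j}G_j(z_j+y)\,dy\ge\frac{g_j^2}{CM}-(L+1)|e_j^+||g_j|+g_j\{F_j(q_j+\xi_j^+)-\tau\}.
\end{equation}

\emph{The basic inequality.} With high probability $-u^+\in\U$, and then $g\in2\U$. Comparing the objective of Step 3 at $\wh u$ and at $-u^+$ gives
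\[
\sum_jw_j\Big\{\int_0^{g_j}G_j(z_j+y)\,dy+\wh\Delta_j(\vartheta_j^+)g_j\Big\}\le\mathbb G .
\]
Insert \eqref{eq:curv}. Then apply Lemma~\ref{lem:score} with $A'=A_4$, noise $\xi^+$ and error $e^++u^+$, which has norm at most $N^\eta E$ whp. We obtain
\[
\frac{\|g\|^2}{CM}\le C\|g\|\big(\|e^+\|+\|\varrho\|\big)+|g\tr(J^{A_4}\xi^++\zeta)|+\mathbb G .
\]
The last two terms are bounded by \eqref{eq:width}. Since $M\lessapprox1$ and $\mathsf b\lessapprox1$, it follows that whp
\[
\|e^+\|+\|g\|\lessapprox1+N^{-0.235\epsilon}E .
\]
For large $N$ this is at most $\max\{N^\eta,N^{-\gamma}E_\ell\}\le E_{\ell+1}$.
\end{proof}

\subsubsection*{The last step}

By induction $(H_{\ell^*})$ holds, with $E=N^\eta$. Consider one of the two final runs, in which $|A|=1$ and $w_j^{A_5}\in\{0,2\}$.

With high probability, all $|e_j|$ and $\bar e_j$ are at most $h^{1/2}E\le N^{\eta-\epsilon/2}$. By \eqref{eq:median} this gives $D=0$. By \eqref{eq:jac} it then gives $B=0$ and $\|\wh J-J_S\|\lessapprox N^{-\epsilon/3}$. In \eqref{eq:u} we now have $\|y\|\lessapprox h^{1/2}E^2$. Hence
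\[
\|e^+\|+\|u^+\|\le C(\sB_S+N^{-\epsilon/6}).
\]
Put $\Psi=\sum_jw_j^{A_5}x_j\psi_j$. By \eqref{eq:xi},
\[
\xi^+-J_S^{-1}\Psi=(I-\wh J^{-1}J^{A_5})\xi-\wh J^{-1}\zeta+(\wh J^{-1}-J_S^{-1})\Psi-\wh J^{-1}(Z+\Psi).
\]
Multiply by $c\tr$. Given $\F$, the first three terms are centered, and whp their standard deviations are at most $CN^{-\gamma}$. Given the observations outside $A_5$, the last term is centered with variance at most $C\max_j|\vartheta_j-q_j|$. This variance is at most $CN^{\eta-\epsilon/2}$ whp. By Chebyshev's inequality, whp
\[
|c\tr(\xi^+-J_S^{-1}\Psi)|\le CN^{\eta-\gamma}\le N^{-\epsilon/6}.
\]
The average of $\Psi$ over the two runs is $\sum_{j\in S}x_j\psi_j$. The total probability of the exceptional events is $\lessapprox N^{-\eta}$, which is below $N^{-\epsilon/200}$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{th:lower}}

Notation introduced in this subsection is local to it.

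\subsubsection*{A family of densities}

Let $\varphi$ be the standard normal density. Put $\alpha=\min(\tau,1-\tau)/2$ and $G(y)=\alpha\{\Phi(y)-1/2\}$. Fix a smooth probability density $\chi_0$ supported in $[2,3]$, and let
\[
f^0(y)=\alpha\varphi(y)+(\tau-\alpha/2)\chi_0(-y)+(1-\tau-\alpha/2)\chi_0(y).
\]
On $[-2,2]$ its distribution function is $\tau+G$. The condition on the constants announced in Section~\ref{sec:ass} is $\fm<\alpha\varphi(0)$ and $L\ge\|f^0\|_{(s)}+1$.

For small $\nu>0$, choose a smooth function $\chi$ with bounded derivatives that vanishes on $[-\nu,\nu]$ and satisfies
\[
|\chi|\le1/\alpha,\qquad \int_{-\infty}^0\chi f^0=-1,\qquad \int_0^\infty\chi f^0=1 .
\]
We obtain it by smoothing the function that equals $-1/\tau$ on the negative axis and $1/(1-\tau)$ on the positive axis. In this way $I_\nu:=\tau(1-\tau)\int\chi^2f^0\to1$ as $\nu\to0$. Constants below may depend on $\nu$.

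Define the densities $f^z=f^0\{1+G(z)\chi\}$. On $[-\nu,\nu]$ the distribution function of $f^z$ is $\tau+G(y)-G(z)$. So its $\tau$-quantile is $z$ whenever $|z|\le\nu$. If $\varepsilon$ is standard normal, then
\begin{equation}\label{eq:markov}
f^z=\E\big[f^0\{1+\tfrac\alpha2\,\mathrm{sign}(z+\varepsilon)\,\chi\}\big].
\end{equation}

Let $\mathcal E=\{j:v_j^2>h_j/2\}$. Since $\lambda_j\le h_j^{1/2}h^{s/2}$,
\begin{equation}\label{eq:exc}
\sum_{j\in\mathcal E}\lambda_j|v_j|\le\sqrt2\,h^{s/2}\to0 .
\end{equation}
Fix $t>0$. Write $tv_j=u_j+d_j$, where $|u_j|\le t|v_j|$, $|d_j|\le\delta\lambda_j$, and $d_j=0$ for $j\in\mathcal E$.

Let $\phi$ be a real Schwartz function with $\phi(0)=1$ whose Fourier transform is supported in $\{1\le|\cdot|\le2\}$. Let $\chi_1$ be a smooth function supported in $[-\nu,\nu]$ that equals one on $[-\nu/2,\nu/2]$. With $b_j^2=h_j/(16\log N)$, define the ripple
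\[
g_j(y;z)=-\frac{\partial}{\partial y}\Big[\chi_1(y)\{G(y)-G(y-d_j)\}\,\phi\Big(\frac{y-z-d_j}{b_j}\Big)\Big],
\]
with $g_j=0$ if $d_j=0$. The function multiplying $\phi$ is $O(|d_j|)$, and so are its derivatives. Since $\lambda_j=4^{s+1}b_j^{s+1}$, we have $\|g_j\|_{(s)}\le C\delta$ and $\|g_j\|_\infty\le C\delta b_j^s$. Thus $f^z+g_j(\cdot;z)$ is a density for every $z$. If $|z+d_j|\le\nu/2$, its distribution function equals $\tau$ at $z+d_j$.

\subsubsection*{Three mixtures}

Let $\theta\sim\mathcal N(0,I-cc\tr)$, so that $c\tr\theta=0$. Put $q_j=x_j\tr\theta$ and $z_j=q_j+u_j$, and define
\[
P_0^\theta=\bigotimes_jf^{q_j},\qquad P_1^\theta=\bigotimes_jf^{z_j},\qquad P_2^\theta=\bigotimes_j\{f^{z_j}+g_j(\cdot;z_j)\}.
\]
Let $\bar P_0$, $\bar P_1$, $\bar P_2$ be their averages over $\theta$. By (A0), $\max_j|q_j|\le h^{1/4}$ with probability tending to one. On that event, and for $\delta$ below a constant $\delta_0$, the laws $P_0^\theta$ and $P_2^\theta$ belong to $\PN$. Their parameters are $\theta$ and $\theta+tc$, so the contrast equals $0$ and $t$, respectively. Under both laws, uniformly on that event,
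\[
\sigma_P(c)\to\sigma_*:=\frac{\{\tau(1-\tau)\}^{1/2}}{\alpha\varphi(0)} .
\]

\begin{lemma}\label{lem:mix}
Suppose that $\delta\le\delta_0$ and $\delta\|d\|\le1$. Then
\begin{align*}
\|\bar P_2-\bar P_1\|_{TV}&\le C(\delta\|d\|+N^{-1}),\\
\chi^2(\bar P_1,\bar P_0)&\le\exp\{I_\nu\|u\|^2/\sigma_*^2\}-1+o(1).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:markov}, data from $\bar P_1$ and $\bar P_2$ can be generated as follows. Draw $\theta$, and draw $W_j=z_j+\varepsilon_j$ with independent standard normal $\varepsilon_j$. Then draw the $Y_j$ independently from
\[
p_j=f^0\{1+\tfrac\alpha2\,\mathrm{sign}(W_j)\chi\}\qquad\text{or from}\qquad p_j+g_j(\cdot;z_j),
\]
respectively. The law of $W$ is the same in both cases, so it suffices to compare the laws of $Y$ given $W$.

Given $W$, the vector $\theta$ is Gaussian with covariance $(I-cc\tr)/2$, because $X\tr X=I$. Under $\bar P_1$ the conditional density of $Y$ is $\prod_jp_j$. On the support of $g_j$ we have $p_j=\alpha\varphi$. Let $\theta$ and $\theta'$ be independent draws from the conditional law. One plus the conditional $\chi^2$-divergence equals
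\[
\E\prod_j(1+\Gamma_j)\le\E\exp\Big(\sum_j\Gamma_j\Big),\qquad\Gamma_j=\int\frac{g_j(y;z_j)\,g_j(y;z_j')}{\alpha\varphi(y)}\,dy .
\]
Here we used that each factor $1+\Gamma_j$ is nonnegative.

If $d_j\ne0$, then $z_j$ has conditional variance $(h_j-v_j^2)/2\ge h_j/4$. Averaging $\phi((y-z_j-d_j)/b_j)$ over $z_j$ damps every frequency of $\phi$ by a factor of at most $\exp\{-h_j/(8b_j^2)\}=N^{-2}$. The same is true for $\phi'$. Hence $|\E g_j(y;z_j)|\le CN^{-2}$, and
\[
\sum_j\E\Gamma_j=\sum_j\int\frac{\{\E g_j(y;z_j)\}^2}{\alpha\varphi(y)}\,dy\le CN^{-3}.
\]
Next, $\|g_j\|_{L_2}\le C|d_j|b_j^{-1/2}$ and $\|\partial_zg_j\|_{L_2}\le C|d_j|b_j^{-3/2}$. So both partial derivatives of $\Gamma_j$ are bounded by $Cd_j^2/b_j^2$. Since $\|X\|=1$, the sum $\sum_j\Gamma_j$ is a Lipschitz function of $(\theta,\theta')$ with squared constant at most
\[
C\sum_j\frac{d_j^4}{b_j^4}\le C\delta^2\sum_jd_j^2b_j^{2s-2}\le C\delta^2\|d\|^2 .
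\]
The last step uses $s\ge1$. By (T4), the conditional $\chi^2$-divergence is at most $C(N^{-3}+\delta^2\|d\|^2)$ for every $W$. This proves the first bound.

For the second bound, note that
\[
\chi^2(f^{z_j},f^{q_j})=\{G(z_j)-G(q_j)\}^2\int\frac{\chi^2f^0}{1+G(q_j)\chi}\le\frac{I_\nu u_j^2/\sigma_*^2}{1-|G(q_j)|/\alpha}.
\]
The last denominator is at least $1/2$, and it tends to one in probability uniformly in $j$. Also $\|u\|\le t$. The claim follows by tensorization, joint convexity of the $\chi^2$-divergence and bounded convergence.
\end{proof}

\subsubsection*{Proof of part (i)}

Suppose that $\Lambda_N(c)\ge\lambda>0$ along a subsequence. Take $\delta=t\le\min\{\delta_0,1\}$ and
\[
d_j=t\,\mathrm{sign}(v_j)\min\{|v_j|,\lambda_j\}\qquad\text{for }j\notin\mathcal E .
\]
Then $\|d\|\le t$ and $u_j^2\le t^2v_j^2-t|v_j||d_j|$. By \eqref{eq:exc}, $\|u\|^2\le t^2(1-\lambda+o(1))$.

By hypothesis, $\wh\Theta/\sigma_*$ converges in law to $Z\sim\mathcal N(0,1)$ under $\bar P_0$, and to $Z+t/\sigma_*$ under $\bar P_2$. Fix $y>0$ and let $H=[\wh\Theta/\sigma_*]_y$. Then
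\[
\bar\E_2H-\bar\E_0H\le2y\|\bar P_2-\bar P_1\|_{TV}+\{\chi^2(\bar P_1,\bar P_0)\,\bar\E_0H^2\}^{1/2}.
\]
Let $N\to\infty$, and use Lemma~\ref{lem:mix} and $\E[Z]_y^2\le1$. This gives
\[
\E[Z+t/\sigma_*]_y-\E[Z]_y\le Cyt^2+\big\{\exp\big(I_\nu(1-\lambda)t^2/\sigma_*^2\big)-1\big\}^{1/2}.
\]
Divide by $t/\sigma_*$ and let $t\to0$. We obtain $P(|Z|\le y)^2\le I_\nu(1-\lambda)$. For large $y$ and small $\nu$ this is a contradiction.

\subsubsection*{Proof of part (ii)}

Fix $\nu$, put $t=3y\sigma_*$, and take $d_j=tv_j$ for $j\notin\mathcal E$. By hypothesis we may take $\delta\to0$. Moreover, for large $N$,
\[
\|u\|^2=t^2\sum_{j\in\mathcal E}v_j^2\le t^2\sum_{j\in\mathcal E}\lambda_j|v_j|\to0 .
\]
Lemma~\ref{lem:mix} gives $\|\bar P_2-\bar P_0\|_{TV}\to0$. The contrast differs by $3y\sigma_*$ between the two mixtures. So under one of them the error exceeds $y\,\sigma_P(c)$ with probability at least $1/2-o(1)$. \hfill$\Box$

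\subsection{Proofs of Lemma~\ref{lem:S}, Theorem~\ref{th:main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Lemma~\ref{lem:S}]
For $w\in[0,1]^N$ and $\Sigma\succeq0$ with trace one, put $\Sigma_j=x_j\tr\Sigma x_j$ and
\[
\Upsilon(w,\Sigma)=\sum_j\{(1-w_j)\Sigma_j+w_j\lambda_j\Sigma_j^{1/2}\}.
\]
This function is continuous, affine in $w$ and concave in $\Sigma$. By the minimax theorem,
\[
\min_w\max_\Sigma\Upsilon=\max_\Sigma\sum_j\min\{\Sigma_j,\lambda_j\Sigma_j^{1/2}\}.
\]
Let $a\sim\mathcal N(0,\Sigma)$. With probability at least $1/4$ we have $|a_j|\ge\Sigma_j^{1/2}$. So the sum on the right is at most
\[
4\,\E\sum_j\min\{a_j^2,\lambda_j|a_j|\}\le4\Lambda_N\,\E\max\{\|a\|^2,\|a\|\}\le8\Lambda_N .
\]
Take a minimizing $w$ and put $S=\{j:w_j\ge1/2\}$. Evaluating $\Upsilon(w,aa\tr)$ at unit vectors $a$ gives $\max\{\sB_S,\sD_S\}\le16\Lambda_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
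If \eqref{eq:normal} holds, apply Theorem~\ref{th:lower}(i) to unit vectors that attain $\Lambda_N$.

Conversely, let $\Lambda_N\to0$. Then $\sB_S\to0$ and $\|J-J_S\|\le L\sD_S\to0$. By Theorem~\ref{th:bahadur}, $c\tr(\wh\theta-\theta)$ equals $c\tr J_S^{-1}\sum_{j\in S}x_j\psi_j$ up to $o_P(1)$. This sum has independent centered terms bounded by $Ch^{1/2}$, and its variance is $\sigma_P^2(c)+o(1)$. The variance $\sigma_P^2(c)$ is bounded away from zero and infinity. The Berry--Esseen theorem gives \eqref{eq:normal}. Finally, $\|\wh J-J\|\to0$ in probability, so $\wh\sigma(c)/\sigma_P(c)\to1$. All these statements are uniform in $P$ and $c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By (P), the regressors add $O(1/N)$ to each leverage. Hence $h_j\asymp h_*$ and $\lambda_j\asymp(\nu_N/N)^{1/2}$. With $S=\{1,\dots,N\}$ we have $\sD_S=0$ and $\sB_S\le C\nu_N^{1/2}$. Both sufficiency claims follow from Theorem~\ref{th:bahadur}, as in the previous proof.

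For a component of $\beta$, the vector $v$ is a normalized linear combination of the residualized regressors. So $|v_j|\le CN^{-1/2}$, and the classical standard error in the original coordinates is of order $N^{-1/2}$. Therefore $\min_j\lambda_j/|v_j|\ge\nu_N^{1/2}/C$ and $\Lambda_N(c)\ge\min\{1,\nu_N^{1/2}/C\}$. Both necessity claims follow from Theorem~\ref{th:lower}, applied along subsequences.
\end{proof}

The entries $h_*$ in the table follow from the leverages of the three dummy matrices. These are $1/T$, $1-(1-1/n)(1-1/T)$ and $1-\prod_l(1-1/n_l)$.

\subsection{Proof of Theorem~\ref{th:dep}}

Put $\mathcal H=\sum_jh_j^{s+1}$ and $\kappa_N=\min\{\log N,\mathcal H^{-1/(2s+2)}\}$, so that $\kappa_N\to\infty$. Choose an integer $k_N\asymp\log N$ with $C_\beta b_\beta^{k_N}\le N^{-4}$, and let $Q=\lceil k_N\kappa_N\rceil$.

Give each observation one of $Q$ colors, independently and uniformly. Discard an observation if another observation of the same individual, at most $k_N$ periods away, has the same color. Let $I_k$ be the set of remaining observations of color $k$. The joint law of $(Y_j)_{j\in I_k}$ is within $N^{-3}$ in total variation of the product of its marginals. This follows by applying the definition of $\beta$-mixing repeatedly; see Yu (1994).

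\emph{The subsamples represent the design.} Before discarding, the Gram matrix of color $k$ is within $N^{-\epsilon/3}$ of $I/Q$ whp, by (T2). The discarded part is dominated by
\[
\sum_{0<|l|\le k_N}\ \sum_{(i,t)}\1\{(i,t)\text{ and }(i,t+l)\text{ both have color }k\}\,x_{it}x_{it}\tr .
\]
For each $l$, the inner sum has mean at most $I/Q^2$, and it splits into two sums of independent terms. By (T2), whp the discarded part has norm at most $3k_N/Q^2$. The same argument applies with the weights $f_j(q_j)$. Thus whp, for all $k$,
\begin{equation}\label{eq:colors}
\Big\|Q\sum_{j\in I_k}x_jx_j\tr-I\Big\|+\|QJ_{I_k}-J\|\le\frac C{\kappa_N},\qquad\Big\|\sum_{j\text{ discarded}}x_jx_j\tr\Big\|\le\frac C{\kappa_N}.
\end{equation}
We condition on colors for which \eqref{eq:colors} holds.

\emph{The estimator.} Let $\wh\theta^{(k)}$ be the estimator of Section~\ref{sec:est} for the design formed by the rows in $I_k$. We pad this design with zero rows to size $N$ and retain all rows. Define $\wt\theta=Q^{-1}\sum_k\wh\theta^{(k)}$.

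The $k$th design has leverages at most $2Qh_j$, so it satisfies (A0) with $\epsilon/2$ in place of $\epsilon$. Its bias functional satisfies
\[
\sB^{(k)}\le CQ^{(s+1)/2}\Big(\sum_{j\in I_k}\lambda_j^2\Big)^{1/2}\le C\mathcal H^{1/4}.
\]
Apply Theorem~\ref{th:bahadur} to each $k$ and take a union bound. Normalizing the $k$th design multiplies the norm of a contrast by at most $(2Q)^{1/2}$. By the Cauchy--Schwarz inequality over $k$, with probability tending to one,
\begin{align*}
\Big|c\tr(\wt\theta-\theta)-\sum_k\sum_{j\in I_k}c\tr(QJ_{I_k})^{-1}x_j\psi_j\Big|
&\le CQ^{(s+1)/2}\Big(\sum_j\lambda_j^2\Big)^{1/2}+CQ^{1/2}N^{-\epsilon/12}\\
&\le C\mathcal H^{1/4}+o(1).
\end{align*}
By \eqref{eq:colors}, the double sum differs from $c\tr J^{-1}\sum_jx_j\psi_j$ by a linear form $\sum_jt_j\psi_j$ with $\sum_jt_j^2\le C/\kappa_N$. Under (D) the covariances of the $\psi_j$ are summable, so
\begin{equation}\label{eq:var}
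\mathrm{Var}\Big(\sum_jt_j\psi_j\Big)\le C\sum_jt_j^2 .
\end{equation}
This proves the representation.

\emph{The normal limit.} The coefficients of the leading term are $O(N^{-\epsilon/2})$, and their squares have a bounded sum. Delete $k_N$ consecutive periods out of every $\lceil N^{\epsilon/4}\rceil$. Choose the offset so that the deleted squared coefficients sum to $O(k_NN^{-\epsilon/4})$. By \eqref{eq:var}, the deleted terms are negligible. The remaining block sums are bounded by $CN^{-\epsilon/4}$, and their joint law is within $N^{-3}$ in total variation of a product law. The Lindeberg central limit theorem completes the proof. \hfill$\Box$

\end{document}
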